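\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\K{\mathbb K}\def\i{\mathrm i}
\def\lv{\langle v\rangle}

\begin{document}
\title{Steady States and Stopping Power of a Moving Point Charge in the Three-Dimensional Screened Vlasov--Poisson--Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A repulsive Coulomb point charge moving at constant velocity through a plasma governed by the screened Vlasov--Poisson--Boltzmann system is considered. For every velocity and every sufficiently small charge $q$, we construct a non-negative steady solution of the nonlinear system. It consists of a Gibbs state, a singular kinetic wave describing Rutherford scattering, and a small remainder. We then prove that the force on the charge obeys the Bohr--Chandrasekhar formula, with the Coulomb logarithm $q^2\log(1/q)$, the exact coefficient, and an error $O(q^2)$.
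\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a point charge that crosses a collisional plasma at constant velocity $-U$. In the frame of the charge, a steady state solves the screened Vlasov--Poisson--Boltzmann (VPB) system
\begin{equation}\label{VPB}
\left\{\begin{aligned}
&v\cdot\nabla_xF-\nabla_x\phi\cdot\nabla_vF=Q(F,F),\\
&(I-\Delta_x)\phi=\int_{\R^3}F\,dv-1+4\pi q\,\delta_0,\\
&(F,\phi)\to(M,0)\ \text{ as }|x|\to\infty,\qquad M(v)=(2\pi)^{-\frac32}e^{-\frac{|v-U|^2}2}.
\end{aligned}\right.
\end{equation}
Here $F(x,v)$, $(x,v)\in\R^3\times\R^3$, is the ion distribution, $\phi$ is the potential, and $q>0$. The hard sphere collision operator is written in the symmetric form
\begin{gather*}
Q(F,G)=Q^+(F,G)-\tfrac12\nu(F)G-\tfrac12\nu(G)F,\qquad \nu(F)=2\pi\int|v-u|F(u)\,du,\\
Q^+(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-u)\cdot\omega|F(v')G(u')\,d\omega\,du,
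\end{gather*}
with $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$. System \eqref{VPB} is the modified VPB system of \cite{LYZ1,LQZ} with the electron density $e^\phi$ replaced by $1+\phi$. Some such change is necessary, because $e^{q/|x|}$ is not locally integrable.

The force on a moving charge, or stopping power, is a classical problem going back to Bohr \cite{Bohr} and Chandrasekhar \cite{Cha}. Linear response theory gives an integral that diverges logarithmically at short distances. It is customarily cut off by hand at the distance of closest approach, and this produces the Coulomb logarithm; see \cite{PM}. Linear theory also predicts that a moving charge is not exponentially screened \cite{SYS}.

Rigorous nonlinear results are more recent. The Cauchy problem for the Vlasov--Poisson system with point charges was solved in \cite{MMP}, and stability near vacuum was proved in \cite{PWY}. Arroyo-Rabasa and Winter \cite{AW} proved Debye screening for a charge at rest. The work closest to ours is that of H\"ofer and Winter \cite{HW}, who derived Bohr's deceleration law from the collisionless screened Vlasov--Poisson system. In their theorem the charge is fast and its interaction potential is smooth, so that no Coulomb logarithm arises. To our knowledge, the logarithm has not been derived from a nonlinear self-consistent kinetic model.

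For the VPB system without a charge, global solutions near Maxwellians were constructed in \cite{Guo1,DY}, the spectrum was analyzed in \cite{LYZ1}, and the Green's function was studied in \cite{LYZ2,LQZ} following Liu and Yu \cite{LY}. Slow steady flows of a neutral gas past an obstacle were constructed in \cite{UA,EGM}. These theories are perturbative, whereas $F-M$ is of order one near a point charge, however small $q$ is.

To reformulate \eqref{VPB}, set
\[
\phi_0=\frac{qe^{-|x|}}{|x|},\quad \phi=\phi_0+\psi,\quad M_q=e^{-\phi_0}M,\quad D_\phi=v\cdot\nabla_x-\nabla\phi\cdot\nabla_v .
\]
The force exerted by the plasma on the charge is
\begin{equation}\label{force}
\mathbf D=-4\pi q\,\nabla\psi(0)=\int_{\R^3}\Big(\int_{\R^3} F\,dv-1\Big)\nabla\phi_0\,dx .
\end{equation}
The linearized collision operator is $Lg=2Q(M,g)=Kg-\nu g$, where $\nu=\nu(M)$ and $Kg=2Q^+(M,g)-\nu(g)M$. Fix $U_0>0$ and $\nu_*>0$ such that $2\nu_*\lv\le\nu\le C\lv$ for $|U|\le U_0$. Let $N_0=\mathrm{span}\{M,vM,|v|^2M\}$, let $P_0$ be the orthogonal projection onto $N_0$ in $L^2(M^{-1}dv)$, and let $P_1=I-P_0$.

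\medskip\noindent\textbf{Notations.} Constants depend only on $U_0$ unless indicated, and $q$ is always small. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(M^{-1}dv)$, and $\|g\|_{\pm\nu}=\|\nu^{\pm1/2}g\|$. The $L^p_x$ norms of $\|f\|$ and $\|f\|_{\pm\nu}$ are denoted by $\|f\|_{L^p}$ and $\|f\|_{L^p_{\pm\nu}}$, and likewise for the weak spaces $L^{p,\infty}$, which carry an equivalent Banach norm. A hat is the Fourier transform in $x$. We put
\begin{gather*}
\rho_f=\int f\,dv,\qquad j_f=\int vf\,dv,\qquad \psi_f=(I-\Delta)^{-1}\rho_f,\\
E=\tfrac12|v|^2+\phi_0,\qquad \mu=e^{-|v|^2/3},\qquad w=e^{-2E/3},\qquad \|f\|_w=\|f/w\|_{L^\infty_{x,v}},\\
\theta(x)=\frac{q\,e^{-a|x|}}{q+|x|},\qquad v_\perp=\frac{x\wedge v}{|x|},\qquad \Omega=1+|v_\perp|^{-9/5},\qquad\Theta=\min\{1,\theta\Omega\},
\end{gather*}
where $a=\frac14\min\{1,\nu_*\}$. Elementary calculations give
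\begin{equation}\label{theta}
1-e^{-\phi_0}+|\nabla(I-\Delta)^{-1}\sigma|\le C\theta\ \text{ if }|\sigma|\le\theta,\quad
\|\theta\|_{L^1\cap L^{3,\infty}}\le Cq,\quad \|\theta\|_{L^4}\le Cq^{\frac34}.
\end{equation}

Our first result is the existence of a steady state at every speed.

\begin{thm}\label{T1}
For each $U_0>0$ there are $q_0,C>0$ such that, for $|U|\le U_0$ and $0<q\le q_0$, system \eqref{VPB} has a distributional solution with
\[
0\le F\le Cw,\qquad \|\psi\|_{W^{2,4}}\le Cq^{3/4},\qquad \Big\|\int\lv^2|F-M|\,dv\Big\|_{L^2+L^{3,\infty}}\le Cq .
\]
It decomposes as $F=M_q+h+f$, where the singular kinetic wave $h$ and the remainder $f$ satisfy
\[
|h|\le Cw^{5/4}\Theta,\qquad |f|\le Cq^{3/5}w .
\]
\end{thm}

The second result identifies the stopping power.

\begin{thm}\label{T2}
For the solution of Theorem \ref{T1}, uniformly in $0<|U|\le U_0$,
\begin{equation}\label{drag}
\mathbf D=4\pi q^2\log\frac1q\;\frac U{|U|^3}\Big(\operatorname{erf}\frac{|U|}{\sqrt2}-\sqrt{\frac2\pi}\,|U|e^{-|U|^2/2}\Big)+O(q^2).
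\end{equation}
Moreover, if $U\neq0$ is fixed and $q$ is small enough, then $\iint\lv^2|F-M|\,dx\,dv=\infty$. Thus the disturbance caused by a moving charge is not exponentially screened.
\end{thm}

\begin{remark}
Formula \eqref{drag} is Chandrasekhar's, and the argument $1/q$ of the logarithm is the ratio of the screening length to the distance of closest approach. No cut-off is imposed. The condition at infinity holds in the integral sense stated in Theorem \ref{T1}. We do not claim uniqueness or dynamical stability. Our problem is steady and collisional, so the theorems do not contain the time-dependent result of \cite{HW}.
\end{remark}

The proof uses two ideas of Li, Qiu and Zhong \cite{LQZ}. The first is to remove a singular kinetic wave by Picard iteration, as in \cite{LY}, before inverting the linearized operator. Here this is done along the exact characteristics. The second concerns the electric nonlinearity, which is not microscopic. They use the Poisson and continuity equations to write its macroscopic part as a sum of derivatives, which are then moved onto the Green's function. The steady form of their identities is
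\begin{equation}\label{key}
\begin{gathered}
\rho_f\nabla\psi_f=\nabla\cdot\Sigma(\psi_f),\qquad j_f\cdot\nabla\psi=\nabla\cdot(\psi j_f)-\psi\nabla\cdot j_f,\\
\Sigma(\psi)=\tfrac12(\psi^2+|\nabla\psi|^2)I-\nabla\psi\otimes\nabla\psi .
\end{gathered}
\end{equation}
The steady Green's function has size $|\xi|^{-2}$ at low frequency. The identities \eqref{key} reduce this to $|\xi|^{-1}$ on the quadratic terms, and the estimates then close in $L^{3,\infty}$, the space used for steady Navier--Stokes flows in \cite{KY}.

Because of the Coulomb singularity we do not estimate any velocity derivative of $F$. In the fluid part, the derivative is moved onto the adjoint Green's function. In the kinetic part we follow the $L^2$--$L^\infty$ scheme of Guo \cite{Guo2}. The usual Jacobian bound is unavailable, and we replace it by a stopping time argument based on the maximal function inequality used by Crippa and De Lellis \cite{CD}.

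Section 2 treats the linearized operator in Fourier variables. Section 3 solves the linear problem in a given singular field. Theorems \ref{T1} and \ref{T2} are proved in Section 4. The estimates on collisions and trajectories are collected in the Appendix, which depends only on the definitions made at the start of Section 3.

\section{Spectral analysis}

For $\lambda\ge0$ and $\xi\in\R^3$ define
\[
A(\lambda,\xi)g=(\lambda+\i v\cdot\xi-L)g+\frac{\i\xi\cdot(v-U)}{1+|\xi|^2}M\rho_g .
\]

\begin{lem}\label{known}
(1) (\cite{CIP,GPS}) $L$ is self-adjoint with null space $N_0$, $K$ is bounded, $P_0Q=0$, and
\begin{gather*}
-(Lg,g)\ge c\|P_1g\|_\nu^2,\qquad \|Q(g,g)\|_{-\nu}\le C\|g\|_\nu^2,\\
|Kg|\le C\sqrt M\|g\|,\qquad \|\lv^{-1}\nabla_v(Kg/\sqrt M)\|_{L^2_v}\le C\|g\| .
\end{gather*}
(2) (\cite{LYZ1}; see also \cite[Lemma 2.2]{LQZ}) $\|e^{-tA(0,\xi)}\|\le Ce^{-c|\xi|^2t/(1+|\xi|^2)}$.
\end{lem}

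The gradient bound follows from Schur's test, since the gradient of Grad's explicit kernel is at most $C\lv|v-u|^{-2}e^{-c|v-u|^2}$. Part (2) is stated in \cite{LYZ1} for $U=0$. Translating $v$ only multiplies the semigroup by $e^{-\i tU\cdot\xi}$.

\begin{lem}\label{adj}
Fix $\Lambda,N>0$. Let $0<\lambda\le\Lambda$, $0<|\xi|\le N$, and $e\in N_0$ with $\|e\|=1$. Then $z=(A(\lambda,\xi)^*)^{-1}e$ satisfies
\[
\|z\|\le\frac{C}{\lambda+|\xi|^2},\qquad \|P_1z\|_\nu+\|M\nabla_v(P_1z/M)\|\le\frac C{|\xi|},\qquad C=C(\Lambda,N).
\]
\end{lem}

\begin{proof}
The first bound is the Laplace transform of Lemma \ref{known}(2). The function $z_1=P_1z$ solves $(\lambda-\i v\cdot\xi-L)z_1=e'$. Here $e'/M$ is a polynomial of degree at most three, and
\[
\|e'\|\le C(1+(\lambda+|\xi|)\|z\|)\le C/|\xi| .
\]
Pairing with $z_1$ and taking real parts gives $\|z_1\|_\nu\le C/|\xi|$. Next,
\[
\zeta:=\frac{z_1}{\sqrt M}=\frac{(Kz_1+e')/\sqrt M}{\lambda+\nu-\i v\cdot\xi}.
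\]
Hence $\|\lv\zeta\|_{L^2_v}+\|\nabla\zeta\|_{L^2_v}\le C/|\xi|$ by Lemma \ref{known}(1), which proves the claim.
\end{proof}

\section{The linear problem}

We call $\psi$ \emph{admissible} if $\Delta\psi\in L^\infty$ and
\begin{equation}\label{adm}
\|\psi\|_{W^{1,\infty}}+\|\psi\|_{L^{3,\infty}}+\|\nabla\psi\|_{L^2}+\|\nabla^2\psi\|_{L^4}\le\kappa:=q^{5/7}.
\end{equation}
For such $\psi$ and $\phi=\phi_0+\psi$, the backward characteristics $(X,V)(s)$ solve
\[
X'=-V,\qquad V'=\nabla\phi(X),\qquad (X,V)(0)=(x,v),\quad x\ne0 .
\]
The field is locally log-Lipschitz away from $0$, and $\frac12|V|^2+\phi(X)$ is conserved. So the flow is unique, global and measure preserving, and it avoids the origin. Along it, $E$ changes by at most $2\kappa$, and $w$ by a bounded factor.

By \cite{DL2}, applied after a cut-off in the conserved energy, bounded distributional solutions of the damped transport equations below are given by integration along characteristics and obey the chain rule. The set $\{x=0\}$ is removable, since the solutions are bounded and $\nabla\phi\in L^1_{\rm loc}$. These solution operators are dominated by
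\[
\T g(x,v)=\int_0^\infty e^{-\nu_*\int_0^s\langle V\rangle}g(X(s),V(s))\,ds,\qquad \T\lv=1/\nu_* .
\]

The unknown and the source are measured by
\begin{align*}
[f]&=\|P_1f\|_{L^2_\nu}+\inf\big\{\|b_1\|_{L^2}+\|b_2\|_{L^{3,\infty}}:\ P_0\hat f=b_1+|\xi|^{-1}1_{\{|\xi|\le1\}}b_2\big\},\\
\|g\|_Y&=\|g\|_{L^{3/2,\infty}_{-\nu}\cap L^2_{-\nu}}+\|\rho_g\|_{L^1}+\big\||\xi|^{-1}P_0\hat g\big\|_{L^{3,\infty}(|\xi|\le1)} .
\end{align*}
We use H\"older's inequality in weak spaces and the Hausdorff--Young inequality $L^{3/2,\infty}\to L^{3,\infty}$, which holds for Hilbert space valued functions. They show that $\|f\|_\nu\le\alpha+\beta$ with
\begin{equation}\label{emb}
\|\alpha\|_{L^2}+\|\beta\|_{L^{3,\infty}\cap L^\infty}+\|\psi_f\|_{L^{3,\infty}}+\|\nabla\psi_f\|_{L^2\cap L^{3,\infty}}\le C[f].
\end{equation}
Since also $\|f\|_\nu\le C\|f\|_w$, interpolation gives
\begin{equation}\label{emb2}
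\|f\|_{L^{3,\infty}_\nu\cap L^4_\nu}+\|\psi_f\|_{W^{2,4}}\le C\big([f]+[f]^{1/2}\|f\|_w^{1/2}\big).
\end{equation}
Note that $\|g\|_Y\le C\|g\|_{L^1_{-\nu}\cap L^2_{-\nu}}$. In particular $|g|\le\theta\nu\mu$ implies $\|g\|_Y\le Cq$.

Let $\chi\in N_0^3$ be determined by $\int v_i\chi_j\,dv=\delta_{ij}$ and $\int\chi\,dv=\int|v|^2\chi\,dv=0$. For admissible $\psi$ and $\lambda>0$ we consider
\begin{equation}\label{lin}
\lambda f+D_\phi f-Lf+M_q(v-U)\cdot\nabla\psi_f-e^{-\phi_0}\rho_f\nabla\psi\cdot\chi=g
\end{equation}
in the space $\mathcal X=\{f:\|f\|_w+\|f\|_{L^2_\nu}<\infty\}$. The last term on the left removes the momentum $\rho_f\nabla\psi$ of the force term, which is a divergence only for a self-consistent potential. It is restored in Section 4.

\begin{thm}\label{L}
There is $\Lambda\ge1$ such that the following holds for small $q$, admissible $\psi$ and $0<\lambda\le\Lambda$. Let $g=g_1+\lambda g_2$ satisfy $\|g/\nu\|_w<\infty$ and $\mathcal S:=\|g_1\|_Y+\|g_2\|_{L^2}<\infty$, and put $\mathcal T=\|\T(|g|/w)\|_{L^\infty}$. Then \eqref{lin} has a unique solution $f\in\mathcal X$, and
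\begin{equation}\label{main}
[f]+\lambda^{1/2}\|f\|_{L^2}\le C(\mathcal S+q^{1/2}\mathcal T),\qquad \|f\|_w\le C(\mathcal S+\mathcal T),
\end{equation}
with $C$ independent of $q,\psi,\lambda$.
\end{thm}

We first prove two a priori estimates for solutions $f\in\mathcal X$, with $\Lambda$ any fixed number.

\subsection{Fluid part}

\begin{lem}\label{fluid}
$[f]+\lambda^{1/2}\|f\|_{L^2}\le C(\mathcal S+q^{1/2}\|f\|_w)$.
\end{lem}

\begin{proof}
Replace $e^{-\phi_0}$ by $1$ in the last two terms on the left of \eqref{lin}. The error is at most $C\theta\mu\|f\|_w$, and we add it to $g_1$. This increases $\mathcal S$ by at most $Cq\|f\|_w$, which is harmless. The equation becomes
\begin{equation}\label{flat}
\lambda f+v\cdot\nabla_xf-Lf+M(v-U)\cdot\nabla\psi_f=g+R,\qquad R=\nabla\phi\cdot\nabla_vf+\rho_f\nabla\psi\cdot\chi .
\end{equation}
By \eqref{adm} and \eqref{emb},
\begin{equation}\label{prod}
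\|f\nabla\psi\|_{L^{3/2,\infty}\cap L^2}+\|f\psi\|_{L^{3/2,\infty}\cap L^2}\le C\kappa[f],\qquad \|f\nabla\phi_0\|_{L^1\cap L^{6/5}}\le Cq\|f\|_w .
\end{equation}

\emph{Step 1: energy.} Multiply \eqref{flat} by $f/M+\psi_f$ and integrate. The transport and field terms on the left add up to $-\int\rho_fU\cdot\nabla\psi_f\,dx=0$, and $\int\rho_f\psi_f\,dx\ge0$. After an integration by parts in $v$, the contribution of $R$ is at most
\[
C\int(|\nabla\psi|+|\nabla\phi_0|)\|f\|_\nu^2\,dx\le C\kappa[f]^2+Cq\|f\|_w^2 .
\]
By Plancherel's theorem and $L^{3,\infty}(|\xi|\le1)\subset L^2$, the source $g_1$ contributes at most $C\|g_1\|_Y[f]$. The source $\lambda g_2$ contributes at most $\frac\lambda2\|f\|_{L^2}^2+C\lambda\|g_2\|_{L^2}^2$. Therefore
\begin{equation}\label{energy}
\lambda\|f\|_{L^2}^2+\|P_1f\|_{L^2_\nu}^2\le C\big(\kappa[f]^2+q\|f\|_w^2+\mathcal S[f]+\mathcal S^2\big).
\end{equation}

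\emph{Step 2: high frequencies.} Take the Fourier transform of \eqref{flat} and pair it with $(v\cdot\xi/|\xi|)P_0\hat f$. Since $N_0$ is finite dimensional, the norm of this function is at least $c\|P_0\hat f\|$. Moving all $v$-derivatives onto it, we find for $|\xi|\ge1$
\[
|\xi|\,\|P_0\hat f\|\le C\Big(\|P_0\hat f\|+|\xi|\,\|P_1\hat f\|+\|\hat g\|_{-\nu}+\|\widehat{f\nabla\psi}\|+\|\widehat{f\nabla\phi_0}\|\Big).
\]
Fix $N$ so large that the first term on the right is absorbed for $|\xi|\ge N$. By \eqref{prod} and $L^{6/5}\subset H^{-1}$,
\begin{equation}\label{high}
\|P_0\hat f\|_{L^2(|\xi|\ge N)}\le C\big(\|P_1f\|_{L^2}+\mathcal S+\kappa[f]+q\|f\|_w\big).
\end{equation}

\emph{Step 3: low frequencies.} The moments of $\nabla\phi_0\cdot\nabla_vf$ against $1,v,|v|^2$ are bounded in $L^1$ by $Cq\|f\|_w$. The rest of $R$ has zero mass and, by the choice of $\chi$, zero momentum. The mass equation reads $\lambda\rho_f+\nabla\cdot j_f=\rho_g$. Hence, by \eqref{key}, the moment of this part of $R$ against $|v|^2/2$ is
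\[
-j_f\cdot\nabla\psi=-\nabla\cdot(\psi j_f)+\psi\rho_{g_1}+\lambda\psi(\rho_{g_2}-\rho_f).
\]
For $|\xi|\le N$ and $e,z$ as in Lemma \ref{adj}, we have $(\hat f,e)=(\hat g+\hat R,z)$. Split $z=P_0z+P_1z$ in the terms containing $g_1$ and $R$, and move the $v$-derivative of $R$ onto $P_1z$. This gives $\|P_0\hat f\|\le C(b_1+|\xi|^{-1}b_2)$ with
\begin{align*}
b_1&=\|\hat g_2\|+|\widehat{\psi\rho_{g_2}}|+|\widehat{\psi\rho_f}|,\\
b_2&=|\xi|^{-1}\big(\|P_0\hat g_1\|+\kappa\|\rho_{g_1}\|_{L^1}+q\|f\|_w\big)+\|\hat g_1\|_{-\nu}+\|\widehat{f\nabla\psi}\|+|\widehat{\psi j_f}| .
\end{align*}
By \eqref{prod} and the Hausdorff--Young inequality,
\[
\|b_1\|_{L^2}+\|b_2\|_{L^{3,\infty}(|\xi|\le N)}\le C(\mathcal S+\kappa[f]+q\|f\|_w).
\]
On $1\le|\xi|\le N$ the $L^{3,\infty}$ norm controls the $L^2$ norm. Together with \eqref{high} this yields
\[
[f]\le C(\|P_1f\|_{L^2_\nu}+\mathcal S+\kappa[f]+q\|f\|_w).
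\]
Combining this with \eqref{energy} proves the lemma for small $q$.
\end{proof}

\subsection{Kinetic part}

\begin{lem}\label{kin}
$\|f\|_w\le C([f]+\mathcal T)$.
\end{lem}

\begin{proof}
Put $\varphi=|f|/w$, $m=\|f\|_w$ and $G(x)=\int e^{-|v|^2}\varphi\,dv$. Integrate \eqref{lin} along characteristics and use Lemma \ref{A1}. For every $\eta>0$ we get
\begin{equation}\label{it}
\varphi\le C\eta m+C_\eta\T G+b,\qquad b=C(\|\nabla\psi_f\|_{L^\infty}+\kappa m+\mathcal T).
\end{equation}
Let $\ell=q^{9/20}$. Integrate \eqref{it} against $e^{-|v|^2}$ and apply Lemma \ref{A3} with $\eta/C_\eta$ in place of $\eta$. For $q\le q(\eta)$,
\[
\sup_{|x|\ge\ell}G\le C\eta m+C'_\eta\|G\|_{L^4}+Cb .
\]
Since $1_{\{|x|\le\ell\}}\le C\ell\theta/q$, Lemma \ref{A2} gives $\T1_{\{|x|\le\ell\}}\le Cq^{1/20}$. Using \eqref{it} again, with another parameter $\eta_1$, we obtain
\[
m\le C\eta_1m+C_{\eta_1}\big(C\eta m+C'_\eta\|G\|_{L^4}+Cq^{1/20}m+Cb\big)+b .
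\]
For $|x|\ge q$ we have $G\le C\|f\|$, so $\|G\|_{L^4}\le Cq^{3/4}m+C\|f\|_{L^4}$. By \eqref{emb2}, both $\|f\|_{L^4}$ and $\|\nabla\psi_f\|_{L^\infty}$ are at most $C([f]+[f]^{1/2}m^{1/2})$. Choose first $\eta_1$, then $\eta$, then $q$ small, and apply Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L}]
Lemmas \ref{fluid} and \ref{kin} give \eqref{main}, and hence uniqueness.

For existence, let $T_\lambda=(\lambda+D_\phi+\nu)^{-1}$. The characteristic formula and the energy identity show that $f=T_\lambda g$ satisfies
\begin{gather*}
\|f\|_w\le C\min\{\|g/\nu\|_w,\lambda^{-1}\|g\|_w\},\\
\lambda\|f\|_{L^2}^2+\|f\|_{L^2_\nu}^2\le C\Big|\int(g,f)\,dx\Big|+Cq\|f\|_w^2 .
\end{gather*}
To justify the energy identity, first truncate $g$ in $x$, so that $f$ decays exponentially.

Equation \eqref{lin} reads $(I-T_\lambda\mathcal A)f=T_\lambda g$, where
\[
\mathcal Af=Kf-M_q(v-U)\cdot\nabla\psi_f+e^{-\phi_0}\rho_f\nabla\psi\cdot\chi,\qquad \|\mathcal Af\|_w+\|\mathcal Af\|_{L^2}\le C\|f\|_{\mathcal X}.
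\]
Thus $\|T_\lambda\mathcal A\|_{\mathcal X\to\mathcal X}\le C\lambda^{-1/2}$ for $\lambda\ge1$. We fix $\Lambda$, independent of $q$, so that this norm is at most $\frac12$ at $\lambda=\Lambda$.

If $(I-T_\lambda\mathcal A)f=k\in\mathcal X$, then $f-k$ solves \eqref{lin} with $g_1=0$ and $g_2=\mathcal Ak/\lambda$. By \eqref{main}, $\|f\|_{\mathcal X}\le C_\lambda\|k\|_{\mathcal X}$, locally uniformly in $\lambda\in(0,\Lambda]$. The resolvent identity shows that $T_\lambda\mathcal A$ is norm continuous in $\lambda$. By the method of continuity, $I-T_\lambda\mathcal A$ is invertible for all $\lambda\in(0,\Lambda]$.
\end{proof}

\section{The nonlinear system}

\subsection{Existence}

We have $D_\phi M_q=M_q\big((v-U)\cdot\nabla\psi-U\cdot\nabla\phi_0\big)$. Therefore $F=M_q+h+f$ solves the first two equations of \eqref{VPB} if
\begin{align}
&D_\phi h+(\nu+\nu(f))h=M_qU\cdot\nabla\phi_0,\label{h}\\
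&D_\phi f-Lf+M_q(v-U)\cdot\nabla\psi_f=Q(f,f)+r(h,f,\sigma),\label{f}\\
&\psi=(I-\Delta)^{-1}(\sigma+\rho_f),\qquad \sigma=e^{-\phi_0}-1+\rho_h,\label{s}
\end{align}
where
\begin{align*}
r(h,f,\sigma)={}&Kh-(1-e^{-\phi_0})L(h+f)+Q(h,h)+2Q^+(h,f)-\nu(h)f\\
&-M_q(v-U)\cdot\nabla(I-\Delta)^{-1}\sigma .
\end{align*}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1: the map.} Let $\mathcal C$ be the set of pairs $(\tilde\sigma,\tilde f)$ such that
\begin{equation}\label{ball}
|\tilde\sigma|\le A_1\theta,\qquad \|\tilde f\|_w\le q^{1/2},\qquad [\tilde f]\le A_2q,
\end{equation}
and such that, for some $G_0,G_1$,
\begin{equation}\label{avg}
v\cdot\nabla_x\tilde f=G_0+\nabla_v\cdot G_1,\qquad |G_0|+|G_1|\le A_3(1+|x|^{-2}).
\end{equation}
The constants $A_i$ are chosen below, independently of $q$. The set $\mathcal C$ is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$.

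Given $(\tilde\sigma,\tilde f)\in\mathcal C$, put $\psi=(I-\Delta)^{-1}(\tilde\sigma+\rho_{\tilde f})$. By \eqref{theta}, \eqref{emb} and \eqref{emb2}, the left side of \eqref{adm} is $O(q^{3/4})$, so $\psi$ is admissible.

Let $h$ be the bounded solution of \eqref{h} with the frequency $\nu+\nu(\tilde f)$, which lies in $[\nu/2,2\nu]$. Since $M_q\le Ce^{-9E/10}$, Lemma \ref{A2} gives
\begin{equation}\label{hb}
|h|\le Cw^{5/4}\Theta,
\end{equation}
with $C$ independent of the $A_i$. Hence $\sigma=e^{-\phi_0}-1+\rho_h$ satisfies $|\sigma|\le A_1\theta$ for a suitable $A_1$, which we now fix. By \eqref{hb}, \eqref{theta} and Lemma \ref{A1},
\begin{equation}\label{rb}
|r(h,\tilde f,\tilde\sigma)|\le C\theta\nu w,\qquad |Q(\tilde f,\tilde f)|\le Cq\nu w .
\end{equation}

Fix $\lambda\in(0,1]$, and let $f$ solve \eqref{lin} with
\[
g=g_1=r(h,\tilde f,\tilde\sigma)+Q(\tilde f,\tilde f)-e^{-\phi_0}\rho_{\tilde f}\nabla\psi\cdot\chi .
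\]
Lemma \ref{A2} and \eqref{rb} give $\mathcal T\le Cq^{3/5}$. We now estimate the three terms of $g$ in $Y$.
\begin{itemize}
\item The first has norm $O(q)$, by \eqref{rb}.
\item The second is microscopic. By Lemma \ref{known} and \eqref{emb2}, its norm is at most $C(A_2)q^{3/2}$.
\item Up to a function bounded by $C\theta\mu$, the third equals $-\rho_{\tilde f}\nabla\psi_{\tilde f}\cdot\chi$. By \eqref{key} this is $-(\nabla\cdot\Sigma(\psi_{\tilde f}))\cdot\chi$. It has zero mass, its norm in $L^{3/2,\infty}\cap L^2$ is at most $C(A_2)q^{3/2}$, and $\|\Sigma(\psi_{\tilde f})\|_{L^{3/2,\infty}}\le C[\tilde f]^2$.
\end{itemize}
Thus $\mathcal S\le Cq+C(A_2)q^{3/2}$, and Theorem \ref{L} yields
\[
[f]\le C_0q+C(A_2)q^{3/2},\qquad \|f\|_w\le Cq^{3/5},
\]
with $C_0$ independent of $A_2$. Take $A_2=2C_0$ and $q$ small. Equation \eqref{lin} gives \eqref{avg} for $f$, with $G_1=f\nabla\phi$ and a fixed $A_3$. So $(\tilde\sigma,\tilde f)\mapsto(\sigma,f)$ maps $\mathcal C$ into itself.

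\emph{Step 2: continuity and the limit $\lambda\to0$.} Let $(\tilde\sigma_n,\tilde f_n)$ converge in $\mathcal C$. Then $\psi_n\to\psi$ in $C^1_{\rm loc}$. Along a subsequence, $h_n$ and $f_n$ converge weakly-$*$, and $f_n$ is bounded in $\mathcal X$ because $\lambda$ is fixed.

The functions $\tilde f_n$ and $h_n$ satisfy equations of the form \eqref{avg} with uniform bounds. By the averaging lemma of \cite{DL1}, their averages against test functions of $v$ are bounded in $H^{1/4}_{\rm loc}(\R^3\setminus\{0\})$, and so converge strongly in $L^2_{\rm loc}$. This suffices to pass to the limit in the collision terms. Indeed, the weak form of $Q^+(f,g)$ is $\iint f(v)g(u)\Phi(v,u)\,du\,dv$ with $\Phi$ continuous of linear growth. In view of the Gaussian bounds, $\Phi$ can be approximated by sums of tensor products. The loss terms are products of a strongly and a weakly convergent factor.

The limits therefore solve the limiting linear problems, whose solutions are unique. Hence the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point. There the terms containing $\chi$ cancel, and we obtain \eqref{h}--\eqref{s} with an extra term $\lambda f$ in \eqref{f}.

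The same compactness allows us to let $\lambda\to0$. The limit solves \eqref{h}--\eqref{s} and satisfies \eqref{ball}, \eqref{hb}, \eqref{rb} and $\|f\|_w\le Cq^{3/5}$. With \eqref{theta}, \eqref{emb} and \eqref{emb2}, this gives every assertion of the theorem except $F\ge0$.

\emph{Step 3: positivity.} With $\tilde\nu=\nu+\nu(f)$ we have
\[
(D_\phi+\tilde\nu)(M_q+h)=M_q\big(\tilde\nu+(v-U)\cdot\nabla\psi\big)\ge\tfrac12\tilde\nu M_q .
\]
Since $M_q\ge ce^{-2E}$, integration along characteristics gives $M_q+h\ge ce^{-2E}$. As $|f|\le q^{1/2}$, the set $\{F<0\}$ is contained in $\{E\ge\frac14\log\frac1q-C\}$.

Write $F=F^+-F^-$ and $m=\|F^-\|_w$. From $Q^+(F,F)\ge-2Q^+(F^+,F^-)$ we get
\[
(D_\phi+\nu)F^-\le1_{\{F<0\}}\big(2Q^+(F^+,F^-)+|\nu(F-M)|F^-\big).
\]
Here $|\nu(F-M)|\le C(\theta+q^{1/2})\nu$ and $F^+\le Cw^{5/4}+q^{1/2}w$. By Lemma \ref{A1},
\[
Q^+(w^{5/4},w)\le Ce^{-5\phi_0/6}w\le C(1+E)^{-1/2}\nu w .
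\]
Thus $(D_\phi+\nu)F^-\le Cm\,(|\log q|^{-1/2}+\theta)\,\nu w$. Lemma \ref{A2} now gives $m\le Cm|\log q|^{-1/2}$, so $m=0$.
\end{proof}

\subsection{The stopping power}

\begin{proof}[Proof of Theorem \ref{T2}]
The function $e^{-\phi_0}-1$ is radial, so \eqref{force} becomes $\mathbf D=\int(\rho_h+\rho_f)\nabla\phi_0\,dx$.

\emph{Step 1: the remainder.} By \eqref{f}, $|f|\le\T|S|$, where
\[
S=Kf-M_q(v-U)\cdot\nabla\psi_f+Q(f,f)+r .
\]
The flow preserves measure, and the adjoint of $\T$ is obtained by reversing $v$. So Lemma \ref{A2} gives
\[
\iint|\nabla\phi_0||f|\,dx\,dv\le C\iint|S|(1+E)^2\Theta\,dx\,dv .
\]
The region $|x|\le q$ contributes $O(q^3)$, because $|S|\le C\nu w$. Elsewhere $E\le1+|v|^2$, and Lemma \ref{known} and \eqref{rb} give $|S|\le C\sqrt M(\|f\|+|\nabla\psi_f|+\theta+q)$. Hence, by \eqref{theta} and \eqref{emb},
\[
\iint|\nabla\phi_0||f|\,dx\,dv\le Cq^3+C\int\theta\,(\|f\|+|\nabla\psi_f|+\theta+q)\,dx\le Cq^2 .
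\]

\emph{Step 2: the kinetic wave.} Since $|\rho_h|\le C\theta$, the regions $|x|\le q$ and $|x|\ge1$ contribute $O(q^2)$ to $\int\rho_h\nabla\phi_0\,dx$. For $q\le|x|\le1$ put $\epsilon=q/|x|+|x|$, $y_s=x-sv$, $n=x/|x|$ and $e=v/|v|$. We compare
\[
h=\int_0^\infty e^{-\int_0^s\tilde\nu}\,M_q(X,V)\,U\cdot\nabla\phi_0(X)\,ds
\]
with its Born approximation
\[
h_0=-qM(v)\int_0^\infty\frac{U\cdot y_s}{|y_s|^3}\,ds=-\frac{qM(v)}{|x||v|}\,\frac{U\cdot(n-e)}{1-n\cdot e}.
\]
We claim that
\begin{equation}\label{born}
\int|h-h_0|\,dv\le C\frac q{|x|}\,\epsilon^{1/150}.
\end{equation}
Both $|h|$ and $|h_0|$ are at most $Cq|x|^{-1}\mu\Omega$, so we may assume that $\epsilon$ is small. Let $\eta=\epsilon^{1/30}$. The velocities with $|v_\perp|\le\eta$ or $|v|\ge1/\eta$ contribute at most $Cq|x|^{-1}\eta^{1/5}$.

For the other velocities, $|y_s|\ge|x||v_\perp|/|v|$ and $|y_s|\ge s|v_\perp|$. Hence $|y_s|\ge\frac12\eta^2(|x|+s)$. Let $s\le s_*:=q^{-1/100}$, and note that $\kappa s_*\le\sqrt q\le\epsilon$. As long as $|X-y_s|\le\frac12|y_s|$, the equations of motion give
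\[
|V-v|\le C\eta^{-4}\frac q{|x|}+\kappa s_*\le C\eta^{-4}\epsilon,\qquad |X-y_s|\le C\eta^{-6}\epsilon|y_s| .
\]
By continuity these bounds hold on all of $[0,s_*]$. On that interval we therefore have
\begin{gather*}
|M_q(X,V)-M(v)|\le C\eta^{-4}\epsilon,\qquad 1-e^{-\int_0^s\tilde\nu}\le\min\{1,Cs/\eta\},\\
\Big|\nabla\phi_0(X)+\frac{qy_s}{|y_s|^3}\Big|\le\frac{Cq}{|y_s|^2}\big(\eta^{-6}\epsilon+\min\{1,|y_s|\}\big).
\end{gather*}
So the two integrands differ by at most
\[
\frac{Cq\eta^{-4}}{(|x|+s)^2}\Big(\eta^{-6}\epsilon+\eta^{-1}(|x|+s)^{1/2}\Big).
\]
The times $s\ge s_*$ contribute at most $Cq^{-1}e^{-\nu_*s_*}$ to $h$ and $Cq\eta^{-4}/s_*$ to $h_0$. Thus $|h-h_0|\le Cq|x|^{-1}\eta^{-10}\epsilon^{1/2}$. Integration over $|v|\le1/\eta$ proves \eqref{born}.

\emph{Step 3: the coefficient.} We have $\int_{q\le|x|\le1}\epsilon^{1/150}|x|^{-3}dx\le C$ and $|\nabla\phi_0+qn|x|^{-2}|\le Cq$. So \eqref{born} gives
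\[
\mathbf D=q^2\log\frac1q\int\frac{M(v)}{|v|}\int_{\mathbb S^2}n\,\frac{U\cdot(n-e)}{1-n\cdot e}\,dn\,dv+O(q^2).
\]
Put $t=n\cdot e$ and $\Pi=I-e\otimes e$. The average of $n\otimes(n-e)/(1-t)$ around the axis $e$ is $\frac12(1+t)\Pi-t\,e\otimes e$. The inner integral is therefore $2\pi\Pi U$. Since $\Pi/|v|=\nabla^2|v|$ and $\Pi UM=\Pi\nabla M$, an integration by parts and Newton's theorem give
\[
2\pi\int M\frac{\Pi U}{|v|}\,dv=4\pi\int M\frac v{|v|^3}\,dv=\frac{4\pi U}{|U|^3}\int_{|v-U|<|U|}M\,dv .
\]
Evaluating the last integral yields \eqref{drag}.

\emph{Step 4: absence of screening.} By \eqref{key}, the momentum balance reads
\[
\nabla\cdot\Big(\int v\otimes v\,(F-M)\,dv+\phi I+\Sigma(\psi)\Big)=-(\rho_F-1)\nabla\phi_0 .
\]
Suppose that $\lv^2(F-M)\in L^1$. Then $\psi\in W^{1,1}\cap W^{1,\infty}$, so the tensor on the left is integrable. Testing against dilated cut-off functions gives $\mathbf D=0$. For fixed $U\ne0$ and small $q$, this contradicts \eqref{drag}.
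\end{proof}

\section{Appendix}

Here we prove the estimates on collisions and trajectories used above. Let
\[
\K\varphi(v)=\int\frac{e^{-|v-u|^2/24}+e^{-|u|^2/24}}{|v-u|}\,\varphi(u)\,du .
\]

\begin{lem}\label{A1}
$Q^+$ is symmetric, and $Q^+(\mu,\mu)=\mu\,\nu(\mu)\le C\nu\mu$. For $\varphi\ge0$,
\begin{gather*}
Q^+(\mu^{5/4},\mu\varphi)+Q^+(\mu,\mu^{5/4}\varphi)+\mu^{5/4}\nu(\mu\varphi)\le C\mu\,\K\varphi,\\
\nu(\mu\varphi)\le C\lv\,\K\varphi(0).
\end{gather*}
In particular $|Kf|\le Cw\,\K(|f|/w)$. Moreover $\K\Omega\le C$, so that $\K\Theta\le C\theta$. For every $\eta>0$,
\[
\K\varphi\le\eta\lv\|\varphi\|_{L^\infty}+C_\eta\int e^{-|u|^2}\varphi\,du .
\]
\end{lem}

\begin{proof}
Carleman's representation is
\[
Q^+(F,G)(v)=2\int\frac{F(u)}{|u-v|}\int_{b\perp u-v}G(v+b)\,db\,du .
\]
It equals $2\iint F(v+b')G(v+b)\delta(b\cdot b')\,db\,db'$, which shows the symmetry. For $b\perp u-v$ we have
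\[
\mu(u)\mu(v+b)=\mu(v)\mu(u+b),\qquad |v+b|^2+|u+b|^2=2\Big|b+\frac{u+v}2\Big|^2+\frac{|u-v|^2}2 .
\]
Integrating in $b$ gives the two bounds on $Q^+$. The bounds on $\nu(\mu\varphi)$ are immediate, and the bound on $K$ follows from $M\le C\mu^{5/4}$.

To bound $\K\Omega$, integrate first in the direction of $x$. This leaves a logarithmic singularity in the orthogonal plane, multiplied by Gaussians. It is integrable against $1+|u_\perp|^{-9/5}$, uniformly in $v$, by H\"older's inequality.

The last inequality follows from $\K1\le C$ when $|v|\ge C/\eta$. For the remaining $v$, remove a small ball around $v$ and the complement of a large ball from the domain of integration.
\end{proof}

\begin{lem}\label{A2}
For admissible $\psi$,
\[
\T(\lv\theta)\le Cq^{3/5},\qquad \T|\nabla\phi_0|\le C(1+E)^2\,\Theta .
\]
\end{lem}

\begin{proof}
Since $|x-X(s)|\le\int_0^s|V|$, we have $\T(\lv\theta)\le Ce^{-a|x|}$ and
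\[
\T|\nabla\phi_0|\le Ce^{-2a|x|}Z,\qquad Z=\int_0^\infty e^{-\nu_*s/2}\,q|X|^{-2}\,ds .
\]
Conservation of energy gives
\begin{equation}\label{closest}
q/|X|+|V|^2\le C(E+\kappa).
\end{equation}
Let $s_*=q^{-1/100}$. By these bounds, the points $|x|\ge s_*$ and the times $s\ge s_*$ give contributions that are smaller than any power of $q$ and obey the stated estimates. So we consider only $|x|,s\le s_*$. For the second estimate it suffices to show that
\[
Z\le C(1+E)\quad\text{and}\quad Z\le Cq(|x|^{-1}+\langle x\rangle^2)\Omega .
\]

\emph{Slow particles: $E\le q^{7/10}$.} By \eqref{closest}, $\theta(X)\le Cq^{7/10}$, $|v|\le Cq^{7/20}$ and $Z\le Cq^{2/5}$. Hence $Z\le Cq|v|^{-12/7}\le Cq\Omega$, and both estimates follow.

\emph{Fast particles: $E\ge q^{7/10}$.} We have $|X|\le Cs_*(1+\sqrt E)$, $\kappa s_*=o(q^{7/10})$ and $-X\cdot\nabla\phi_0\ge\phi_0$. Therefore
\[
\frac{d^2}{ds^2}\frac{|X|^2}2=|V|^2-X\cdot\nabla\phi\ge E-2\kappa-\kappa|X|\ge\frac E2 .
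\]
Let $|X|$ attain its minimum $d$ on $[0,s_*]$ at $s_0$. Then
\begin{equation}\label{convex}
|X(s)|^2\ge d^2+\tfrac12E(s-s_0)^2 .
\end{equation}
For $p=13/12$ this gives $\int_0^{s_*}\theta(X)^p\,ds\le Cq/\sqrt E$. Apply H\"older's inequality for the finite measure $\langle V\rangle e^{-\nu_*\int_0^s\langle V\rangle}ds$. It yields
\[
\T(\lv\theta)\le C\big(q\sqrt{(1+E)/E}\big)^{1/p}\le Cq^{3/5}.
\]

Next, \eqref{convex} and \eqref{closest} give $Z\le Cq/(d\sqrt E)\le C\sqrt E$. Also $s_0\le C|x|/\sqrt E$, and $|X|\le|x|$ on $[0,s_0]$. Since $(X\wedge V)'=X\wedge\nabla\psi$, we obtain
\[
Cd\sqrt E\ge|X\wedge V|(s_0)\ge|x||v_\perp|-C_1\kappa|x|^2/\sqrt E .
\]
If $|v_\perp|\ge2C_1\kappa|x|/\sqrt E$, it follows that $Z\le Cq/(|x||v_\perp|)$. Otherwise, using $\kappa^{7/5}=q$ and $E\ge|v_\perp|^2/2$,
\[
Z\le C\sqrt E\Big(\frac{\kappa|x|}{\sqrt E\,|v_\perp|}\Big)^{7/5}\le Cq|x|^{7/5}|v_\perp|^{-9/5}.\qedhere
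\]
\end{proof}

\begin{lem}\label{A3}
For each $\eta>0$ there are $q(\eta),C_\eta>0$ with the following property. If $q\le q(\eta)$, $\psi$ is admissible, $G=G(x)\ge0$ is a bounded Borel function and $|x|\ge q^{9/20}$, then
\[
\int e^{-|v|^2}\T G(x,v)\,dv\le\eta\sup G+C_\eta\|G\|_{L^4}.
\]
\end{lem}

\begin{proof}
We may assume that $\psi$ is smooth. Indeed, mollification preserves \eqref{adm} and the flows converge. So the inequality passes to the limit for continuous $G$, and it extends to Borel $G$ by regularity of measures.

Up to an error $\frac\eta2\sup G$, we may restrict the integration to $|v|\le R$ and $s\le R$, with $R=R(\eta)\geq1$. By \eqref{closest}, then $|V|\le C_R$ and $|X|\ge c_Rq$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put $\Gamma(y)=C(q|y|^{-3}+\mathcal M|\nabla^2\psi|(y))$. For a suitable $C$,
\[
|\nabla\phi(y)-\nabla\phi(y')|\le(\Gamma(y)+\Gamma(y'))|y-y'| ;
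\]
see \cite{CD} for the term containing $\psi$. With $x$ fixed, define
\[
B_s=\Big\{|v|\le R:\ \int_0^s\Gamma(X(\tau;x,v))\,d\tau\le\frac1{8R}\Big\}.
\]
For $v,v'\in B_s$ and $s\le R$, the difference $Y$ of the two trajectories satisfies
\[
|Y'(\tau)+(v-v')|\le\frac1{4R}\sup_{[0,s]}|Y|,\qquad 0\le\tau\le s .
\]
Hence $\sup_{[0,s]}|Y|\le2s|v-v'|$, and then $|Y(s)|\ge\frac s2|v-v'|$. So $v\mapsto X(s)$ is injective on $B_s$, and it maps Lebesgue measure to a measure of density at most $8s^{-3}$. Since $|X(s)-x|\le C_Rs$, for every $H\ge0$ we get
\begin{equation}\label{push}
\int_0^R\int_{B_s}H(X(s))\,dv\,ds\le C_R\int_{|y-x|\le C_R,\ |y|\ge c_Rq}\frac{H(y)}{|x-y|^2}\,dy .
\end{equation}

Suppose that $|v|\le R$ and $v\notin B_R$. Then the integral of $\Gamma(X(s))$ over the times at which $v\in B_s$ equals $1/(8R)$. Taking $H=\Gamma$ in \eqref{push}, and using $|x|^{-2}\in L^{4/3}_{\rm loc}$ and the maximal theorem, we find
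\[
\big|\{|v|\le R\}\setminus B_R\big|\le C_R\big(q^{1/10}\log(1/q)+\kappa\big).
\]
For small $q$, these velocities contribute at most $\frac\eta2\sup G$. The velocities in $B_R$ contribute at most $C_R\|G\|_{L^4}$, by \eqref{push} with $H=G$.
\end{proof}

\end{document}
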